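\documentclass[reqno,12pt]{amsart}

\parskip = \medskipamount
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\cl}{\overline}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conf}{\operatorname{Conf}}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[PMCs Above the Mountain Pass Level]{Prescribed Mean Curvature Min-Max Theory Above the Mountain Pass Level}
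\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete asymptotically flat manifold of dimension $3\le n+1\le 7$ contains a closed, almost embedded hypersurface of constant mean curvature $c$, for every $c>0$. This confirms a conjecture of X.~Zhou. In higher dimensions the same is true up to a singular set of dimension at most $n-7$. For $3\le n+1\le 7$, we also find a closed hypersurface in $\R^{n+1}$ with mean curvature $h$ whenever $h$ converges in $C^1$ to a constant $c>0$ at infinity and $\limsup_{x\to\infty}|x|(c-h(x))<1/\pi$. Neither result assumes that the mountain pass level lies below the energy of a sphere at infinity. The proofs use min-max over necklaces made of a large number of balls.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{PMC Hypersurfaces in Euclidean Space}
A problem of Yau \cite{Y} asks which functions on $\R^3$ arise as the mean curvature of a closed embedded surface of given genus. We study the version in which the topology is free and the hypersurface is \emph{almost embedded}, meaning that its sheets may touch but not cross. A closed hypersurface of this kind with mean curvature $h$ will be called an $h$-PMC. Such hypersurfaces arise as critical points of
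\[
A^h(\Omega)=\area(\bd\Omega)-\int_\Omega h.
\]

Suppose that $h$ tends to a constant $c>0$ at infinity. In $\R^3$, Caldiroli and Musina \cite{CM1,CM2} used the mapping method to give sufficient conditions for the existence of branched immersed spheres of mean curvature $h$. Using the min-max theory of Zhou and Zhu \cite{ZZ,ZZ1}, Mazurowski \cite{Maz} proved that there is an $h$-PMC in $\R^{n+1}$, $3\le n+1\le7$, under four hypotheses:
\begin{itemize}
\item[(H1)] $h\to c$ smoothly at infinity;
\item[(H2)] $|\nabla h\cdot x|<\sigma h$ near infinity, for some $\sigma<1$;
\item[(H3)] $h$ satisfies the admissibility condition of \cite{ZZ1};
\item[(H4)] the mountain pass level $\omega$ of $A^h$ is less than $A^c(B_{n/c})$.
\end{itemize}
Here $A^c(B_{n/c})$ is the energy of the Euclidean ball whose boundary has mean curvature $c$. Hypothesis (H4) keeps the min-max sequence from sliding off to infinity, and it fails whenever $h\le c$. Stryker \cite{St} has since treated a disjoint class of functions, which satisfy $h\le C|x|^{-1-\alpha}$.

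Our first result removes (H2) and (H3), and gives two conditions under which (H4) is not needed either.

\begin{theorem}\label{main}
Let $3\le n+1\le 7$ and $c>0$, and let $h$ be a smooth function on $\R^{n+1}$ with $|h-c|+|\nabla h|\to0$ at infinity. Assume any one of the following:
\begin{itemize}
\item[(i)] $\omega<A^c(B_{n/c})$;
\item[(ii)] $\limsup_{x\to\infty}|x|\,(c-h(x))<1/\pi$;
\item[(iii)] $h>2^{-1/n}c$ everywhere.
\end{itemize}
Then there is a smooth, closed, almost embedded hypersurface which bounds a bounded region and has mean curvature $h$ with respect to the outward normal.
\end{theorem}

Case (i) contains Theorem 1 of \cite{Maz}. Case (iii) is in the spirit of \cite{BeCe} and \cite{CM2}. The main case is (ii), which puts no restriction on $h$ in any compact set. We have not been able to decide whether convergence to a positive constant is sufficient by itself, and we do not claim that $1/\pi$ is sharp.

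\subsection{CMC Hypersurfaces in Asymptotically Flat Manifolds}
Since the work of Huisken and Yau \cite{HY}, it has been known that many asymptotically flat ends are foliated by spheres of small constant mean curvature (CMC). Zhou \cite[p.~2711]{ZS} conjectured that an asymptotically flat manifold of low dimension contains a closed CMC hypersurface for every prescribed value $c$ of the mean curvature; see also \cite[Conjecture 1.1]{MZ}. In dimension three, Theorem 2 of \cite{Maz} proves this under the hypothesis
\begin{itemize}
\item[(H)] the mountain pass level of $A^c$ is less than its Euclidean value.
\end{itemize}
Mazurowski and Zhu \cite{MZ} then used inverse mean curvature flow to verify (H) for 3-manifolds of non-negative scalar curvature whose end is not Euclidean. This settled the conjecture for 3-manifolds of non-negative scalar curvature. We prove it in general. See Definition \ref{afd} for the precise meaning of asymptotic flatness, which is weaker than in \cite{Maz} and \cite{MZ}.

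\begin{theorem}\label{main2}
Let $(M^{n+1},g)$ be a complete asymptotically flat manifold without boundary, with $n+1\ge3$, and let $c>0$. Then $M$ contains a closed, almost embedded hypersurface of constant mean curvature $c$. It is smooth if $n+1\le7$, and in general it is smooth outside a closed set of Hausdorff dimension at most $n-7$.
\end{theorem}

The boundary must be empty, as is observed in \cite{MZ} for the Schwarzschild exterior. When the mountain pass hypothesis fails, our argument gives more than one solution.

\begin{theorem}\label{main3}
In the setting of Theorem \ref{main2}, if $(\mathrm H)$ fails then $M$ contains infinitely many connected $c$-CMCs. In the setting of Theorem \ref{main}, if $h>0$, $\limsup_{x\to\infty}|x|(c-h)\le0$, and $(\mathrm{H4})$ fails, then there are infinitely many connected $h$-PMCs.
\end{theorem}

\subsection{Outline of Proof}
Scale so that $c=n$. A sphere at infinity then has energy $E=A^n(B_1)=|B_1|$.

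We close up the ends by gluing two copies of $M$ into a very large flat torus, and apply the min-max theorems of Zhou \cite{Z} and Dey \cite{Dey} there. The Heintze--Karcher inequality bounds the area of the resulting hypersurfaces, which takes the place of (H2) and of the monotonicity trick in \cite{Maz}. It also shows that the energy lost at infinity is an integer multiple of $E$. It is therefore enough to find a min-max value which stays away from $E\Z$.

If $\omega<E$, the mountain pass supplies one. Otherwise, take a large power of two $k$ and consider all \emph{necklaces}: unions of $k$ balls whose centers lie on a common circle of latitude of a large coordinate sphere. Far out, this family has energy at most $kE$. As the coordinate sphere shrinks to a radius just below $k/\pi$, each ball picks up an error smaller than $E/k$, so the energy stays below $(k+1)E$. At that radius the balls are forced to overlap, and the energy drops below $kE$. We obtain a relative homotopy class whose min-max value is less than $(k+1)E$.

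The main step is to show that this value is greater than $kE$. A mod 2 intersection argument shows that the necklaces link with a family of sets made of $k$ widely separated, nearly round drops of critical size. Since $\omega\ge E$, each drop has energy at least $E$. A drop with energy exactly $E$ is itself a solution.

Several of these ideas have well-known antecedents. The use of many bubbles, whose interaction eventually destroys a mod 2 class, is due to Bahri and Coron \cite{BC}. It was applied on unbounded domains by Bahri and Lions \cite{BL}. Rings of bubbles appear in perturbative constructions for radial data, for instance in \cite{WY} and \cite{CMu}. Our dual cycle comes from the mod 2 topology of configuration spaces \cite{Fu,Hu}. The quantization argument follows Montiel and Ros \cite{MR} and the later work \cite{CiM,DM,JN}.

\subsection{Organization}
Section \ref{back} fixes notation and records the results we need on closed manifolds. Section \ref{approx} introduces the approximate problems and proves energy quantization. Section \ref{neck} estimates the min-max value of the necklaces. Section \ref{find} proves the three theorems and gives examples.

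\section{Background and Notation}\label{back}

Let $(N^{n+1},g)$ be a Riemannian manifold with $n\ge2$, and let $h$ be a smooth function on $N$. We write $\C(N)$ for the compactly supported Caccioppoli sets, with the $\mathbf F$-topology. Thus $\Omega_i\to\Omega$ means that $\vol(\Omega_i\Delta\Omega)\to0$ and that the boundaries converge as varifolds. By Reshetnyak's theorem, it is enough to have convergence in volume together with convergence of the perimeters. See \cite{Mag} for the basic facts about these sets. The symbols $\area$ and $\vol$ refer to $g$. In a coordinate chart, $|\Omega|$, $P(\Omega)$, and $B_t(x)$ denote Euclidean volume, perimeter, and balls.

\begin{defn}
A mountain pass path is a continuous path $\{\Omega_t\}_{t\in[0,1]}$ in $\C(N)$, contained in a fixed compact set, with $\Omega_0=\emptyset$ and $A^h(\Omega_1)<0$. The mountain pass level $\omega$ is the infimum of $\max_tA^h(\Omega_t)$ over all such paths.
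\end{defn}

The restriction to a fixed compact set does not change the level defined in \cite{Maz}; see Sections 3.2 and 4.2 there.

\begin{defn}\label{pmcdef}
An $h$-PMC is a non-empty compact hypersurface $\Sigma$ of finite area with the following properties.
\begin{itemize}
\item[(i)] There is a closed, nowhere dense set $S\subset\Sigma$ of dimension at most $n-7$, empty if $n\le6$, such that $\Sigma\setminus S$ is smoothly immersed with mean curvature $h$ with respect to a unit normal $\nu$.
\item[(ii)] Near each point of $\Sigma\setminus S$, the hypersurface is a finite list of graphs $u_1\le\dots\le u_q$.
\item[(iii)] $\int_\Sigma\div_\Sigma V=\int_\Sigma h\,g(V,\nu)$ for every vector field $V$.
\end{itemize}
We say that $\Sigma$ \emph{bounds} $\Omega\in\C(N)$ if $\Omega$ is a union of components of $N\setminus\Sigma$, the normals of consecutive graphs in (ii) point in opposite directions, and $\Omega$ consists locally of the regions out of which they point. The \emph{energy} of $\Sigma$ is then $\area(\Sigma)-\int_\Omega h$, where every sheet is counted.
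\end{defn}

Property (iii) is automatic when $S$ is empty. If $h>0$ and $\Sigma$ bounds $\Omega$, then consecutive sheets have opposite mean curvature vectors, so they meet in a null set. In this case $\Sigma=\bd\Omega$ with multiplicity one.

Now let $N$ be closed. Let $X$ be a cubical complex with a subcomplex $Z$, and let $\Phi_0\colon X\to\C(N)$ be continuous. Any compact triangulated pair is homeomorphic to such a pair $(X,Z)$. The min-max value of $\Phi_0$ is
\[
L=\inf_{\{\Phi_i\}}\ \limsup_{i\to\infty}\ \max_X A^h\circ\Phi_i,
\]
where $\{\Phi_i\}$ ranges over the $(X,Z)$-homotopy class of $\Phi_0$, as defined in \cite{Dey} for constant $h$ and in \cite{Z} otherwise. We use only two features of this class. It contains the constant sequence $\Phi_0$, and its members are sequences of continuous maps with $\Phi_i|_Z\to\Phi_0|_Z$ uniformly.

\begin{prop}\label{closed}
Assume either that $h$ is a positive constant, or that $N$ is orientable, $n+1\le7$, and $\int_Nh>0$. If $L>0$ and $L>\max_ZA^h\circ\Phi_0$, then there is an $h$-PMC which bounds a set $\Omega$ and has energy $L$.
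\end{prop}

\begin{proof}
The first case is \cite[Theorem 3.5]{Dey}. In the second case, choose good pairs $(g_i,h_i)$, in the sense of \cite[Section 3.3]{Z}, converging smoothly to $(g,h)$. Their min-max values $L_i$ converge to $L$. By \cite[Theorem 1.7 and Section 3]{Z}, there are closed embedded hypersurfaces $\Sigma_i=\bd\Omega_i$ with mean curvature $h_i$, energy $L_i$, and Morse index at most $\dim X$. Their areas are bounded because $N$ is closed. We pass to the limit as in \cite{Sh,Z,St}, and recall the argument since $h$ is arbitrary.

Stable pieces of $\Sigma_i$ satisfy curvature estimates \cite{SS,ZZ1}. Hence a subsequence converges smoothly, sheet by sheet, away from finitely many points, and the limit has the structure in Definition \ref{pmcdef} there. Let $y$ be one of the exceptional points. There cannot be $\dim X+1$ disjoint annuli about $y$ in each of which $\Sigma_i$ is unstable for all large $i$. So in a punctured neighborhood of $y$, the limit is stable and has curvature at most $C/\dist(\cdot,y)$. Its tangent cones at $y$ are thus stable minimal cones which are smooth and embedded away from the vertex. These are hyperplanes \cite{Si}. It follows that the limit splits near $y$ into finitely many ordered sheets, each of density one at $y$. Each sheet extends smoothly across $y$ by Allard's theorem \cite{Al} and elliptic regularity. No area concentrates at $y$, by the monotonicity formula, so the limit has energy $L$. It is non-empty since $L>0$.
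\end{proof}

The next lemma is needed only when $n+1\ge8$.

\begin{lem}\label{lusin}
Let $\Sigma$ be an $h$-PMC in a closed manifold $N$. The set of points of $N$ having a nearest point on $\Sigma$ that lies in $S$ has volume zero.
\end{lem}

\begin{proof}
Embed $N$ isometrically in $\R^D$, so that $\Sigma$ is the support of an $n$-varifold with bounded mean curvature. Let $\mathbf N$ be the set of $(p,u)\in S\times S^{D-1}$ with $\dist_{\R^D}(p+su,\Sigma)=s$ for some $s>0$. Santilli \cite{Sa} proved that the unit normal bundle of such a support is $\mathcal H^{D-1}$-null over any $\mathcal H^n$-null set. Hence $\mathcal H^{D-1}(\mathbf N)=0$.

Let $\mathbf V$ be the set of unit tangent vectors $(p,v)$ of $N$ with $p\in S$ and $\dist_g(\exp_p(tv),\Sigma)=t$ for some $t>0$. If $(p,v)\in\mathbf V$ and $w\perp T_pN$, then $(q-p)\cdot(v+w)\le C|q-p|^2$ for all $q\in\Sigma$, with $C$ independent of $q$. Thus $(p,(v+w)/|v+w|)\in\mathbf N$. Locally this embeds $\mathbf V\times B^{D-n-1}$ in $\mathbf N$ by a bi-Lipschitz map, so $\mathcal H^n(\mathbf V)=0$ by Eilenberg's inequality. The set in question lies in the union of $S$ and the image of $\mathbf V\times(0,\infty)$ under the exponential map, and so it is null.
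\end{proof}

\section{The Approximate Problems}\label{approx}

\subsection{Set Up}

\begin{defn}\label{afd}
A smooth, complete, connected manifold $(M^{n+1},g)$ without boundary is asymptotically flat if the complement of some compact set consists of $m\ge1$ ends, $m$ finite, each diffeomorphic to $\{|x|>R_*\}\subset\R^{n+1}$, and if in these coordinates
\[
|g-\delta|+|x|\,|\bd g|+|\bd^2g|\to0\quad\text{as }|x|\to\infty.
\]
We set $r=|x|$ on the ends and $r=R_*$ elsewhere.
\end{defn}

By scaling we may assume that $c=n$; note that $|x|(c-h)$ is scale invariant. We treat two settings at once:
\begin{itemize}
\item[(A)] $M=\R^{n+1}$ with $3\le n+1\le7$, and $|h-n|+|\nabla h|\to0$ at infinity;
\item[(B)] $M$ is asymptotically flat with $n+1\ge3$, and $h\equiv n$.
\end{itemize}
Put $E=|B_1|$ and $\phi(\rho)=(n+1)\rho^n-n\rho^{n+1}$. In Euclidean space $A^n(B_\rho)=E\phi(\rho)$, and $\phi$ has its unique maximum at $\phi(1)=1$.

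\subsection{Closing Up the Ends}
Fix a cutoff $0\le\zeta\le1$ which equals one on $[0,1]$ and zero on $[3/2,\infty)$. For large integers $j$, replace $g$ and $h$ on the ends by
\[
g_j=\delta+\zeta(r/j)(g-\delta),\qquad h_j=n+\zeta(r/j)(h-n).
\]
Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$. In the flat torus $T_j=\R^{n+1}/20mj\Z^{n+1}$, remove the balls of radius $2j$ about the points $q_l=10jl\,e_0$, $0\le l<2m$. Glue two copies of $\{r\le2j\}\subset M$ to the $2m$ boundary spheres by translating coordinates. This gives a closed manifold $(N_j,g_j)$. Extend $h_j$ by the constant $n$, and extend $r$ by the distance to the nearest $q_l$. We abbreviate the functional $A^{h_j}$ on $N_j$, or $A^h$ on $M$, to $A$.

The region $\{r<j\}\subset N_j$ consists of two exact copies of $\{r<j\}\subset M$. For $R\ge R_*$ and $j>R$, the region $\{r>R\}$ is a connected subset of $T_j$, on which we use the flat coordinates. There is a decreasing function $\eps(R)\to0$, independent of $j$, such that
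\begin{equation}\label{eps}
|g_j-\delta|+r|\bd g_j|+|\bd^2g_j|+|h_j-n|+|\bd h_j|\le\eps(R)\quad\text{on }\{r> R\}.
\end{equation}
In setting (A), $N_j$ is the torus $T_j$, and $\int h_j>0$ for large $j$. So Proposition \ref{closed} applies to $N_j$ in both settings.

The manifolds $N_j$ have uniformly bounded geometry. Hence there are $c_0,v_0>0$, independent of $j$, such that
\begin{equation}\label{iso}
\area(\bd G)\ge c_0\vol(G)^{n/(n+1)}\quad\text{whenever }\vol(G)\le v_0.
\end{equation}
By the monotonicity formula, we may also assume that an $h_j$-PMC has area at least $c_0$ in the unit ball about each of its points. In particular, an area bound controls both the number and the diameters of its components.

\subsection{Energy Quantization}
Suppose that an $h_j$-PMC $\Sigma$ bounds $\Omega$ in $N_j$. Let $d=\dist(\cdot,\Sigma)$ on $\Omega$ and $d=0$ elsewhere. This is a $1$-Lipschitz function. For $p$ on a sheet of $\Sigma\setminus S$, let
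\[
\ell(p)=\sup\{t\ge0:\ d(\exp_p(-t\nu))=t\}.
\]
By Lemma \ref{lusin}, almost every point of $\Omega$ has the form $\exp_p(-t\nu)$ with $0<t\le\ell(p)$. If $r(p)\ge R+2$, then \eqref{eps} and the Heintze--Karcher comparison \cite{HK} give
\begin{equation}\label{hk}
\ell(p)\le1+\eps'(R),\qquad \operatorname{Jac}(p,t)\le(1-t)_+^n+\eps'(R)\quad\text{for }t\le\ell(p).
\end{equation}
Here $\operatorname{Jac}$ is the Jacobian of $(p,t)\mapsto\exp_p(-t\nu)$, and $\eps'(R)\to0$ as $R\to\infty$.

\begin{lem}\label{quant}
Let $\Sigma_j$ be $h_j$-PMCs of bounded area which bound sets $\Omega_j$. Suppose that $\Sigma_j\cup\Omega_j$ lies in a ball of fixed radius about a point $z_j$ with $r(z_j)\to\infty$. Then, along a subsequence, the energy of $\Sigma_j$ converges to an integer multiple of $E$.
\end{lem}

\begin{proof}
Translate $z_j$ to the origin, and assume that $\vol(\Omega_j)\to\mu$. Property (iii) of Definition \ref{pmcdef}, applied to the position vector, gives $n\area(\Sigma_j)=n(n+1)\vol(\Omega_j)+o(1)$. So the areas converge to $(n+1)\mu$ and the energies converge to $\mu$.

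By \eqref{hk},
\[
\vol(\Omega_j)\le\frac1{n+1}\int_{\Sigma_j}\big(1-(1-\ell)_+^{n+1}\big)+o(1),
\]
and therefore $\int_{\Sigma_j}(1-\ell)_+^{n+1}\to0$. Thus, for each $s>0$, the segments of length $\ell\ge1-s$ cover $\Omega_j$ up to a set of volume $o(1)$. For $0<t<1$, \eqref{hk} also gives
\begin{align*}
\vol\{d_j>t\}&\le\mu(1-t)^{n+1}+o(1),\\
\vol\{0<d_j\le t\}&\le\mu-\mu(1-t)^{n+1}+o(1).
\end{align*}
The left sides add up to $\mu+o(1)$, so both are equalities up to $o(1)$.

Pass to a subsequence such that $d_j\to d$ uniformly. Then $0\le d\le1$, $d$ is $1$-Lipschitz, and $|\{d>t\}|=\mu(1-t)^{n+1}$. Let $K=\{d=1\}$. If $d(x)>0$, then $x$ is a limit of points on segments whose lengths tend to one. The endpoints of these segments accumulate at a point of $K$ within distance $1-d(x)$ of $x$. Hence $d=(1-\dist(\cdot,K))_+$, and the $s$-neighborhood of $K$ has volume $\mu s^{n+1}$ for all $s\in(0,1)$. Letting $s\to0$ shows that $K$ is finite and that $\mu=E\cdot\#K$.
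\end{proof}

\begin{prop}\label{alt}
Let $\Sigma_j$ be $h_j$-PMCs which bound sets $\Omega_j\subset N_j$ and whose energies converge to a finite number $L$. After passing to a subsequence, one of the following holds.
\begin{itemize}
\item[(i)] The $\Sigma_j$ lie in a fixed region $\{r\le R'\}$ and $\area(\Sigma_j)\to\infty$. This cannot happen in setting $(\mathrm A)$.
\item[(ii)] There is a possibly empty union $\Sigma_j'$ of components of $\Sigma_j$ which lies in $\{r<j\}$, bounds a subset of $\{r<j\}$, and whose energy converges to an element of $L+E\Z$.
\end{itemize}
\end{prop}

\begin{proof}
Fix a large $R$. By \eqref{hk}, the open subset of $\{r>R+5\}$ on which $3/2<d_j<2$ has volume zero, so it is empty. Since $\{r>R+5\}$ is connected, along a subsequence either $d_j\ge2$ or $d_j\le3/2$ on all of this region.

In the first case $\Sigma_j\subset\{r\le R+5\}$ and $\Omega_j\supset\{r>R+5\}$. Then $\int_{\Omega_j}h_j\to\infty$, so $\area(\Sigma_j)\to\infty$. In setting (A), apply the first variation formula to the position vector in each copy of $B_{R+6}$. It shows that the area of $\Sigma_j$ in that copy equals $-\frac1n\int_{B_{R+6}\setminus\Omega_j}\div(hx)$. This is bounded, a contradiction.

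In the second case, \eqref{hk} gives
\[
\vol(\Omega_j\cap\{r>R+5\})\le\Big(\frac1{n+1}+2\eps'(R)\Big)\area(\Sigma_j).
\]
If $R$ was chosen large enough, the energy is therefore at least $\frac1{2(n+1)}\area(\Sigma_j)-C(R)$. So the areas are bounded, and $\Sigma_j$ has boundedly many components, each of bounded diameter. Choose $r_j\in[j/3,j/2]$ such that $\Sigma_j$ avoids $\{|r-r_j|\le5\}$. Since $d_j\le3/2$, the set $\Omega_j$ avoids $\{r=r_j\}$. Let $\Sigma'_j=\Sigma_j\cap\{r<r_j\}$. Along a subsequence, the remaining components fall into clusters of bounded diameter whose mutual distances diverge. The rest of $\Omega_j$ splits accordingly, again because $d_j\le3/2$. Applying Lemma \ref{quant} to each cluster gives (ii).
\end{proof}

Call a number $L$ as in Proposition \ref{alt} a \emph{limiting critical value}. Here $j$ may run through a subsequence.

\begin{corollary}\label{crit}
\begin{itemize}
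\item[(i)] If some limiting critical value is not in $E\Z$, then $M$ contains an $h$-PMC. In setting $(\mathrm A)$, it can be chosen to bound a bounded set.
\item[(ii)] If $h>0$ and only finitely many subsets of $M$ are connected $h$-PMCs, then the limiting critical values have finite image in $\R/E\Z$.
\end{itemize}
\end{corollary}

\begin{proof}
In the first case of Proposition \ref{alt}, the part of $\Sigma_j$ in one of the two copies of $M$ is an $h$-PMC in $M$. In the second case the same is true of $\Sigma_j'$, which is non-empty if $L\notin E\Z$. This proves (i). Under the assumptions of (ii), $\Sigma_j$ has multiplicity one. So the first case is impossible, and there are only finitely many possibilities for $\Sigma_j'$. Each of them determines the bounded set that it bounds, and hence determines its energy.
\end{proof}

\section{Necklaces}\label{neck}

\subsection{A Single Drop}
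Fix a cutoff $\chi$ which equals one on $[0,10]$ and is supported in $[0,11)$. For $r(x)$ large, let $F^x_s$ be the flow of $V_x(y)=\chi(|y-x|)(y-x)$. On $B_5(x)$, and for $s\le\log2$, this is the dilation about $x$ by the factor $e^s$. Define
\[
b_x(\Omega)=\frac d{ds}\bigg|_{s=0}A(F^x_s\Omega)=\int_{\bd\Omega}\div_{\bd\Omega}V_x-\int_\Omega\div(h_jV_x).
\]
This is continuous in $(x,\Omega)$. Everything in this subsection applies in $M$ as well as in $N_j$. Let $s_0=1/(2n+2)$.

\begin{defn}
Write $B=B_5(x)$ and $B'=B_{11}(x)\setminus B_5(x)$. A set $\Omega$ is $\tau$-round at $x$ if
\[
\big||\Omega\cap B|-E\big|+\big|P(\Omega;B)-(n+1)E\big|+|\Omega\cap B'|+P(\Omega;B')<\tau.
\]
\end{defn}

\begin{lem}\label{drop}
There are $\tau_0,\kappa,R_1>0$, independent of $j$, such that the following holds when $r(x)\ge R_1$ and $\Omega$ is $\tau_0$-round at $x$.
\begin{itemize}
\item[(i)] $\frac{d^2}{ds^2}A(F^x_s\Omega)\le-\kappa$ for $|s|\le s_0$.
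\item[(ii)] If $\Omega$ is compactly contained in $B_5(x)$, then its dilates about $x$ by factors $\lambda\in[0,2]$ form a mountain pass path. The maximum $J_x(\Omega)$ of $A$ along this path is attained at $\lambda=e^s$ for some $|s|<s_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Omega$ be $\tau$-round at $x$ and write $\eps=\eps(r(x)-11)$. For $|s|\le s_0$, the second derivative of $\area(\bd F^x_s\Omega)$ is $n^2(n+1)Ee^{ns}+O(\tau+\eps)$. The second derivative of the volume term is
\begin{align*}
\int_{\bd F^x_s\Omega}\div(h_jV_x)\,g_j(V_x,\nu)&=n(n+1)\int_{F^x_s\Omega}\div V_x+O(\tau+\eps)\\
&=n(n+1)^2Ee^{(n+1)s}+O(\tau+\eps).
\end{align*}
Since $(n+1)e^{-s_0}>n$, this proves (i). In case (ii), the energy of the dilate by $\lambda$ is $E\phi(\lambda)+O(\tau+\eps)$. The claim follows because $\phi(2)<0$ and $\phi$ has its unique maximum at $1$.
\end{proof}

A $\tau_0$-round set $\Theta$ as in (ii) will be called a \emph{drop} at $x$. Comparing with the Euclidean functional and using the isoperimetric inequality, we find
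\begin{gather}
b_x(\Theta)=n\big(P(\Theta)-(n+1)|\Theta|\big)+O(\eps),\label{bform}\\
J_x(\Theta)=\frac{P(\Theta)^{n+1}}{(n+1)^{n+1}|\Theta|^n}+O(\eps)\ge E-C\eps,\label{Jform}
\end{gather}
where again $\eps=\eps(r(x)-11)$. For the rest of Section \ref{neck} we make the following assumption.
\begin{itemize}
\item[$(*)$] $\omega\ge E$, and there is $R_2\ge R_1$ such that no ball $B_{10}(x)\subset M$ with $r(x)\ge R_2$ contains an $h$-PMC together with a set that it bounds.
\end{itemize}

\begin{prop}\label{strict}
There is $\tau_1\in(0,\tau_0)$ with the following property. For every compact set $K\subset M\cap\{r\ge R_2\}$, there is $\eta_1>0$ such that $J_x(\Theta)\ge E+\eta_1$ whenever $x\in K$ and $\Theta\subset B_4(x)$ is $\tau_1$-round at $x$.
\end{prop}

\begin{proof}
Suppose instead that $\limsup J_{x_i}(\Theta_i)\le E$ for a sequence of such pairs. Pass to limits $x_i\to x$ and $\Theta_i\to\Theta\subset\cl B_4(x)$ in $L^1$. If $\tau_1$ is small, lower semicontinuity of perimeter and the isoperimetric inequality show that $\Theta$ is a drop at $x$. Lower semicontinuity also gives $J_x(\Theta)\le E$. On the other hand, every drop at $x$ has $J_x\ge\omega\ge E$. So there is $|s_*|<s_0$ such that $\Theta_*=F^x_{s_*}\Theta$ satisfies $A(\Theta_*)=E$ and $b_x(\Theta_*)=0$. If $F^x_{-s_*}\Theta'$ is any drop at $x$, then Lemma \ref{drop} gives
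\begin{equation}\label{nehari}
A(\Theta_*)\le J_x(F^x_{-s_*}\Theta')\le A(\Theta')+\frac{b_x(\Theta')^2}{2\kappa}.
\end{equation}
Take $\Theta'$ to be the image of $\Theta_*$ under the flow of a vector field for a short time $t$. Then $b_x(\Theta')=O(t)$, so the first variation of $A$ vanishes at $\Theta_*$.

It remains to prove regularity. Let $y\in\cl\Theta_*$ and $\Theta'\Delta\Theta_*\Subset B_\rho(y)$. Let $a$ and $a'$ be the areas of $\bd\Theta_*$ and $\bd\Theta'$ in $B_\rho(y)$. The perimeter measure has no atoms, so $a\to0$ uniformly in $y$ as $\rho\to0$. If $\rho$ is small and $a'\le a$, then \eqref{nehari} applies, and $|b_x(\Theta')|=|b_x(\Theta')-b_x(\Theta_*)|\le C(a+\rho^{n+1})$. Hence
\[
a\le a'+C\rho^{n+1}+Ca^2,
\]
and this also holds trivially if $a'>a$. Choosing $\Theta'=\Theta_*\setminus B_{\rho'}(y)$ with $\rho'\uparrow\rho$, and absorbing $Ca^2$, gives $a\le C\rho^n$. Therefore $a\le a'+C\rho^{n+1}$ for every $\Theta'$. By the regularity theory for such almost minimizers \cite{Ta}, $\bd\Theta_*$ is an embedded $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-7$, which is empty if $n\le6$. Since the first variation vanishes, the regular part is smooth with mean curvature $h$. Thus $\bd\Theta_*$ is an $h$-PMC, contrary to $(*)$.
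\end{proof}

\subsection{The Lower Bound}
Let $\conf_k$ be the manifold of $k$-point subsets of $\R^n=\operatorname{span}(e_1,\dots,e_n)$. Let $\mathcal L_k\subset\conf_k$ consist of the subsets which lie on a line parallel to $e_1$. This is a submanifold of dimension $k+n-1$.

\begin{lem}\label{planet}
For every power of two $k\ge1$, there is a compact submanifold $\Y_k\subset\conf_k$ without boundary, of dimension $(n-1)(k-1)$, which meets $\mathcal L_k$ transversally in exactly one point. Each configuration in $\Y_k$ has barycenter $0$ and mutual distances at least $100$.
\end{lem}

\begin{proof}
Let $\Y_1$ consist of the configuration $\{0\}$. Given $\Y_k$, choose $\Lambda_k\ge10$ such that all of its configurations lie in the ball of radius $\Lambda_k$ about $0$. Let $\Y_{2k}$ consist of the configurations
\[
(Y+10\Lambda_ku)\cup(Y'-10\Lambda_ku),\qquad Y,Y'\in\Y_k,\quad u\in S^{n-1}.
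\]
The two halves can be recovered from the mutual distances, and $u$ can be recovered from their barycenters. So $\Y_{2k}$ is an embedded copy of $\Y_k\times\Y_k\times S^{n-1}$ modulo the free involution $(Y,Y',u)\mapsto(Y',Y,-u)$.

Such a configuration is in $\mathcal L_{2k}$ exactly when $Y,Y'\in\mathcal L_k$ and $u=\pm e_1$. This gives one point of the quotient. Along a vector tangent to both $\Y_{2k}$ and $\mathcal L_{2k}$, all $2k$ points have the same velocity orthogonal to $e_1$. This velocity is zero, since the barycenter is fixed. The barycenters of the halves then show that $\dot u=0$, and $\dot Y=\dot Y'=0$ by induction. As the dimensions are complementary, the intersection is transverse.
\end{proof}

Fix a power of two $k$. In this subsection, constants $C$ may depend on $k$, $M$, and $h$, but not on $j$. We will choose a small $\sigma>0$, and then a large $R\ge R_2+20$ with $\eps(R-20)\le\sigma$.

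\begin{defn}
Let $\U$ be the open set of all $\Omega\in\C(N_j)$ for which there are points $p_1,\dots,p_k$, with $r(p_i)>R-5$ and mutual distances greater than $50$, such that
\begin{equation}\label{Udef}
\vol\Big(\Omega\,\Delta\bigcup_iB_1(p_i)\Big)<\sigma,\qquad\area(\bd\Omega)<k(n+1)E+\sigma.
\end{equation}
\end{defn}

Each $\Omega\in\U$ has canonical centers. Indeed, the function $y\mapsto(|\Omega\cap B_1(y)|-E/2)_+$ vanishes on $B_3(p_i)\setminus B_2(p_i)$. Let $x_i$ be its barycenter on $B_3(p_i)$. Then $|x_i-p_i|\le C\sigma$, and the set $\{x_i\}$ is independent of the choice of the $p_i$ and continuous in $\Omega$.

Apply the divergence theorem to a vector field of length at most one which is supported in $B_2(p_i)$ and equals the unit normal on $\bd B_1(p_i)$. This gives $P(\Omega;B_2(p_i))\ge(n+1)E-C\sigma$ for every $i$. Together with \eqref{Udef}, it shows that $\Omega$ is $C\sigma$-round at each $x_i$.

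Let $Q$ be the manifold of unordered $k$-tuples of points of $T_j\times\R$ with distinct first entries. Define a continuous map
\[
f\colon\U\to Q,\qquad f(\Omega)=\{(x_i,b_{x_i}(\Omega))\}_{i=1}^k.
\]
Let $W\subset Q$ consist of the tuples $\{(t_ie_0+y_i,0)\}$ with $\{y_i\}\in\Y_k$ and $R\le t_i\le10j-R$. Thus each point moves independently along a segment which starts near $q_0$ and ends near $q_1$. For large $j$, the set $W$ is a compact submanifold with corners, of codimension
\[
k(n+2)-k-(n-1)(k-1)=2k+n-1.
\]
Its boundary $\bd W$ is the set where some $t_i$ equals $R$ or $10j-R$. For $\eta>0$ put
\[
\W=\{\Omega\in\U:\ f(\Omega)\in W,\ A(\Omega)\le kE+\eta\}.
\]

\begin{prop}\label{barrier}
One can choose $\sigma$, $R$, and $\eta$, independent of $j$, so that the following hold for large $j$:
\begin{itemize}
\item[(i)] $A\ge kE-o(1)$ on $\W$ as $j\to\infty$;
\item[(ii)] $\W$ is closed in $\C(N_j)$;
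\item[(iii)] $f(\W)$ does not meet $\bd W$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Omega\in\W$. We first separate the drops from the rest of $\Omega$ by a standard truncation argument. For $t\in[3,4]$, let $v(t)=\vol(\Omega\setminus\bigcup_iB_t(x_i))<\sigma$. The inequality
\[
-v'(t)\le2(n+1)\sigma^{1/(n+1)}v(t)^{n/(n+1)}
\]
holds on a set of positive measure. Otherwise $v$ would be positive on $[3,4)$, and integration would give $v(3)^{1/(n+1)}\ge2\sigma^{1/(n+1)}$. Choose such a $t$ for which the usual slicing formulas hold, and set
\[
\Theta_i=\Omega\cap B_t(x_i),\qquad G=\Omega\setminus\bigcup_i\Theta_i,\qquad\Gamma=\Omega\cap\bigcup_i\bd B_t(x_i).
\]
Then $\area(\Gamma)\le-2v'(t)\le C\sigma$, so $\Theta_i$ is $\tau_1$-round at $x_i$ if $\sigma$ is small. By \eqref{iso},
\begin{equation}\label{cut}
\area(\Gamma)+\vol(G)\le C\sigma^{1/(n+1)}\area(\bd G).
\end{equation}

Choose $|s_i|<s_0$ with $A(F^{x_i}_{s_i}\Theta_i)=J_{x_i}(\Theta_i)$, and let $F$ be the composition of the maps $F^{x_i}_{s_i}$. These maps have disjoint supports and $b_{x_i}(\Omega)=0$. Lemma \ref{drop}(i) therefore gives $A(\Omega)\ge A(F\Omega)$. Moreover,
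\[
A(F\Omega)=\sum_iJ_{x_i}(\Theta_i)+\area(\bd FG)-2\area(F\Gamma)-\int_{FG}h_j.
\]
The bi-Lipschitz constant of $F$ is bounded in terms of $n$. By \eqref{cut}, we can now fix $\sigma$ so small that
\begin{equation}\label{key}
A(\Omega)\ge\sum_{i=1}^kJ_{x_i}(\Theta_i)+C^{-1}\area(\bd G).
\end{equation}
If $r(x_i)\le j-20$, then $J_{x_i}(\Theta_i)\ge\omega\ge E$. Otherwise $J_{x_i}(\Theta_i)\ge E-o(1)$ by \eqref{Jform}. This proves (i).

Next let $\xi=\eta+\eps(R-20)$, and let $j$ be large. By \eqref{key}, we have $\area(\bd G)\le C\xi$ and $|J_{x_i}(\Theta_i)-E|\le C\xi$. From $b_{x_i}(\Omega)=0$ and \eqref{cut} we get $|b_{x_i}(\Theta_i)|\le C\xi$. Equations \eqref{bform} and \eqref{Jform} now yield
\[
|\Theta_i|=E+O(\xi),\qquad P(\Theta_i)=(n+1)E+O(\xi).
\]
The quantitative isoperimetric inequality \cite{FMP} provides points $p_i'$ with $|\Theta_i\Delta B_1(p_i')|\le C\xi^{1/2}$. Fix $R$ so large, and take $\eta$ so small, that $|p_i'-x_i|\le1$ and that \eqref{Udef} holds for the points $p_i'$ with $\sigma/2$ in place of $\sigma$. These points have mutual distances at least $98$ and satisfy $r(p_i')\ge R-1$. Hence every limit of elements of $\W$ lies in $\U$. Since $A$ and $f$ are continuous, (ii) follows.

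Finally, suppose that $f(\Omega)\in\bd W$. Then some $x_i$ lies in a copy of the compact set $K=\{R\le r\le R+\Lambda_k\}\subset M$. Proposition \ref{strict} and \eqref{key} give $A(\Omega)\ge kE+\eta_1-o(1)$. Decreasing $\eta$ so that $\eta<\eta_1/2$ proves (iii).
\end{proof}

\begin{prop}\label{link}
Let $j$ be large, let $X$ be a compact triangulated manifold of dimension $2k+n$ with boundary $Z$, and let $\Phi_0\colon X\to\C(N_j)$ be continuous. Assume that
\begin{itemize}
\item[(i)] $A\circ\Phi_0\le kE$ on $Z$;
\item[(ii)] exactly one point $z_0\in Z$ is mapped into $\W$, and $f\circ\Phi_0|_Z$ is smooth and transverse to $W$ in some chart about $z_0$.
\end{itemize}
Then the min-max value of $\Phi_0$ is at least $kE+\eta$.
\end{prop}

\begin{proof}
If not, there are continuous maps $\Phi\colon X\to\C(N_j)$ with $A\circ\Phi\le kE+\eta$ and with $\Phi|_Z$ arbitrarily close to $\Phi_0|_Z$. The set $O=\Phi^{-1}(\U)$ is open. By Proposition \ref{barrier}, $K=\Phi^{-1}(\W)$ is a compact subset of $O$, and $f\circ\Phi$ is a map of pairs
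\[
(O,O\setminus K)\to(Q\setminus\bd W,\ Q\setminus W).
\]
Pull back the mod 2 Thom class of the properly embedded submanifold $W\setminus\bd W\subset Q\setminus\bd W$. By excision this gives a class in $H^{2k+n-1}(X,X\setminus K;\Z_2)$. Let $u$ be its image in $H^{2k+n-1}(X;\Z_2)$. Since $Z=\bd X$, we have $u[Z]=0$.

On the other hand, choose a small closed disk $D\subset Z$ about $z_0$ with $\Phi_0(D)\subset\U$. The compact set $\Phi_0(Z\setminus\operatorname{int}D)$ is disjoint from the closed set $\W$. So if $\Phi|_Z$ is close enough to $\Phi_0|_Z$, then $K\cap Z\subset\operatorname{int}D$, and $f\circ\Phi$ and $f\circ\Phi_0$ are homotopic as maps $(D,\bd D)\to(Q\setminus\bd W,Q\setminus W)$. Thus $u[Z]$ is the mod 2 intersection number of $f\circ\Phi_0|_D$ with $W$. This equals one by (ii), a contradiction.
\end{proof}

\subsection{The Upper Bound}
Let $\gamma=\max\{0,\limsup_{r\to\infty}r(n-h)\}$. In setting (B) we have $\gamma=0$.

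\begin{prop}\label{upper}
Suppose that $\pi\gamma<\theta<1$. If $k$ is a sufficiently large power of two, then for all large $j$ there is a family $\Phi_0$ which satisfies the hypotheses of Proposition \ref{link} and has $\max_XA\circ\Phi_0\le(k+\theta)E$.
\end{prop}

\begin{proof}
Choose $\gamma'>\gamma$ and $0<\beta<1$ with $\pi\gamma'/\beta=\theta$, and put $R_0=\beta k/\pi$. Choose $1<\rho_*<(n+1)/n$ with $\phi(\rho_*)<(1-\theta)/2$. In the first three steps, $o(\cdot)$ refers to $k\to\infty$ and is uniform in $j$.

\emph{Step 1: The beads.} For $r(x)\ge R_0$ and $0\le\rho\le\rho_*$, consider the ellipsoid
\[
D(x,\rho)=\{y:\ g_j|_x(y-x,y-x)<\rho^2\}\subset B_2(x).
\]
By \eqref{eps}, $g_j$ differs on this set from the flat metric $g_j|_x$ by $o(1/R_0)$. Also $h_j\ge n-(\gamma+o(1))/R_0$ there. Therefore
\begin{equation}\label{bead}
A(D(x,\rho))\le E\Big(\phi(\rho)+\frac{\gamma}{R_0}\rho^{n+1}+o(1/R_0)\Big)\le E\Big(1+\frac\theta k\Big).
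\end{equation}
The last step uses $\max_\rho(\phi(\rho)+t\rho^{n+1})=(1-t/n)^{-n}=1+t+O(t^2)$ and $\gamma'/R_0=\theta/k$.

If $G\subset D(x,\rho)$, the isoperimetric inequality gives $A(G)\ge((n+1)/\rho_*-n-o(1))|G|\ge c_1|G|$, with $c_1>0$ independent of $k$. Since $A(U\cup D)+A(U\cap D)\le A(U)+A(D)$, induction shows that any beads $D_1,\dots,D_k$ satisfy
\begin{equation}\label{sub}
A\Big(\bigcup_{i=1}^kD_i\Big)\le\sum_{i=1}^kA(D_i)-c_1\sum_{i=2}^k|D_i\cap D_{i-1}|.
\end{equation}

\emph{Step 2: The family.} Consider the sequences $(\alpha_i,\rho_i)_{i\in\Z}$ with
\[
\alpha_i\le\alpha_{i+1},\qquad\alpha_{i+k}=\alpha_i+2\pi,\qquad\rho_{i+k}=\rho_i\in[0,\rho_*].
\]
Let $X'$ be the space of these sequences modulo the shift $i\mapsto i+1$. A sequence is determined by its gaps $\alpha_{i+1}-\alpha_i$, its radii, and the sum $\alpha_1+\dots+\alpha_k$. The shift permutes the gaps and radii cyclically and adds $2\pi$ to the sum. So $X'$ is a mapping torus with fiber $\Delta^{k-1}\times[0,\rho_*]^k$. Let
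\[
X=X'\times\{(a,w)\in[0,\infty)\times\R^{n-1}:\ R_0^2\le a^2+|w|^2\le9j^2\}.
\]
This is a compact triangulable manifold of dimension $2k+n$. In the coordinates about $q_0=0$, define
\[
x_i=(a\cos\alpha_i,\,a\sin\alpha_i,\,w),\qquad\Phi_0=\bigcup_{i=1}^kD(x_i,\rho_i).
\]
By \eqref{bead} and \eqref{sub}, we have $A\circ\Phi_0\le(k+\theta)E$.

The map $\Phi_0$ is continuous in volume, and we check that its Euclidean perimeter is continuous. Two strictly convex sets have opposite normals at no more than one common boundary point. Hence the inclusion-exclusion formula holds for the perimeter of a union of beads. The perimeter of an intersection of beads is continuous in the parameters, because the limiting intersection of closed beads is either a convex body with interior or has at most one point. Thus $\Phi_0$ is continuous in the $\mathbf F$-topology.

\emph{Step 3: The faces of low energy.} Suppose that $a=0$, or that $\alpha_i=\alpha_{i+1}$ or $\rho_i\in\{0,\rho_*\}$ for some $i$. Then one bead is empty, or is contained in another, or has energy at most $E\phi(\rho_*)+o(1)$. On all of these faces of $Z=\bd X$ we obtain
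\begin{equation}\label{low}
A\circ\Phi_0\le kE-\tfrac13(1-\theta)E.
\end{equation}

Now consider the inner face $a^2+|w|^2=R_0^2$. Here $\sum_{i=2}^k|x_i-x_{i-1}|\le2\pi R_0=2\beta k$. So at least $k\frac{1-\beta}{1+\beta}-1$ of the indices $2\le i\le k$ satisfy $|x_i-x_{i-1}|\le1+\beta$. Let $i$ be such an index and put $\lambda=(1-\beta)/8$. If $\rho_{i-1},\rho_i\ge1-\lambda$, then both beads contain the ball of radius $\lambda$ about the midpoint of $x_{i-1}$ and $x_i$. Otherwise one of the two beads has energy at most $E\phi(1-\lambda)+o(1)$. Each bead occurs for at most two indices. Hence \eqref{sub} gives $A\circ\Phi_0\le(k+\theta)E-c_2k$, with $c_2>0$ independent of $k$. We now fix $k$ so large that \eqref{low} holds on this face too.

\emph{Step 4: The outer face.} Choose $\sigma$, $R$, $\eta$ for this $k$ by Proposition \ref{barrier}, and let $j$ be large. By \eqref{low} and Proposition \ref{barrier}(i), the only points of $Z$ that can be mapped into $\W$ are interior points of the face $a^2+|w|^2=9j^2$. On this face the beads are round balls in the region where $g_j=\delta$ and $h_j=n$. So $A\circ\Phi_0\le kE$ there by \eqref{sub}.

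Suppose that a necklace on this face belongs to $\U$. Each ball $B_1(p_i)$ meets some bead, and no bead meets two of them. Hence the $k$ beads are far apart, and
\[
f\circ\Phi_0=\big\{\big(x_i,\ n(n+1)E\rho_i^n(1-\rho_i)\big)\big\}_{i=1}^k.
\]
Write $x_i=t_ie_0+y_i$ with $y_i\in\R^n$. The tuple above lies in $W$ exactly when every $\rho_i=1$, every $t_i>0$, and $\{y_i\}\in\Y_k$. Indeed, $t_i=(9j^2-|y_i|^2)^{1/2}$ is then automatically in $(R,10j-R)$. Near such a point, $Z$ is parameterized by the radii $\rho_i$ and the configuration $\{y_i\}\in\mathcal L_k$. By Lemma \ref{planet} there is exactly one such point, and the intersection with $W$ is transverse. The corresponding necklace consists of $k$ unit balls with centers at least $100$ apart, so it does belong to $\W$.
\end{proof}

\section{Finding the PMCs and CMCs}\label{find}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
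By Corollary \ref{crit}(i), it is enough to find a limiting critical value outside $E\Z$.

Suppose first that $\omega<E$. Choose a mountain pass path in $M$ with maximum energy $E'<E$. For large $j$, view it as a map $[0,1]\to\C(N_j)$, with $Z=\{0,1\}$. By \eqref{iso}, there is $v_1>0$ independent of $j$ such that $A(G)\ge\frac{c_0}2\vol(G)^{n/(n+1)}$ whenever $\vol(G)\le v_1$. The endpoint of the path therefore has volume greater than $v_1$, and every path with nearby endpoints contains a set of volume $v_1$. So the min-max values lie in $[\frac{c_0}2v_1^{n/(n+1)},E']$. Proposition \ref{closed} gives a limiting critical value in $(0,E)$. This covers case (i) of Theorem \ref{main}.

Now suppose that $\omega\ge E$. If $(*)$ fails, there is already an $h$-PMC which bounds a bounded set. So assume $(*)$. In Theorem \ref{main2}, and in case (ii) of Theorem \ref{main}, we have $\pi\gamma<1$. Fix $\theta\in(\pi\gamma,1)$, and take $k$ and $\Phi_0$ from Proposition \ref{upper}. By Proposition \ref{link}, the min-max values $L_j$ satisfy
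\begin{equation}\label{window}
\max_ZA\circ\Phi_0\le kE<kE+\eta\le L_j\le(k+\theta)E
\end{equation}
for large $j$, with $\eta$ independent of $j$. Proposition \ref{closed} gives a limiting critical value strictly between $kE$ and $(k+1)E$.

In case (iii) of Theorem \ref{main}, take $k=1$, $X=\cl B_{3j}(q_0)\times[0,3]$, and $\Phi_0(x,\rho)=B_\rho(x)$. Since $h\to n$ at infinity, $h_*=\inf h$ lies in $(2^{-1/n}n,n]$. Thus
\[
A\circ\Phi_0\le E\big((n+1)\rho^n-h_*\rho^{n+1}\big)\le(n/h_*)^nE<2E,
\]
and $A\circ\Phi_0\le0$ when $\rho\in\{0,3\}$. On the face $|x|=3j$ the energy is at most $E$. As in Step 4 above, the only point of $Z$ mapped into $\W$ is $(3je_0,1)$, and the intersection is transverse. Propositions \ref{link} and \ref{closed} give a limiting critical value in $(E,2E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In both settings we have $h>0$, $\gamma=0$, and $\omega\ge E$. Suppose that there are only finitely many connected $h$-PMCs. They lie in a compact set, so $(*)$ holds. For every $\theta\in(0,1)$, \eqref{window} then produces a limiting critical value in $(kE,(k+\theta)E]$ for some $k$. As $\theta\to0$, these values represent infinitely many classes in $\R/E\Z$. This contradicts Corollary \ref{crit}(ii).
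\end{proof}

\subsection{Examples}
Section 4.4 of \cite{Maz} considers the metrics $(1+tv)^4g_{\text{euc}}$ on $\R^3$, where $v=1/r$ near infinity. It finds a $2$-CMC when $\Delta v<0$ on $B_2$ and $t>0$ is small. Theorem \ref{main2} gives a $c$-CMC for every $c>0$, every such $v$, and every $t$ for which $1+tv>0$. This includes metrics of negative mass.

For a Euclidean example, suppose that $0<h\le c$, $\nabla h\to0$, and $c-h=o(1/|x|)$. The isoperimetric inequality shows that (H4) fails. Hence there are infinitely many connected $h$-PMCs by Theorem \ref{main3}, with no symmetry assumption on $h$.

Within this class, all solutions may be forced to be large. Given $\Lambda>1$, take $h$ to be radial, with $h'(r)>0$ for $r>0$ and $h<1/\Lambda$ on $\cl B_\Lambda$. Let $\Sigma$ be a connected $h$-PMC which bounds a bounded set $\Omega$. At a point $p\in\Sigma$ farthest from the origin we have $h(p)\ge n/|p|$, so $|p|>\Lambda$. Variation by translations gives $\int_\Omega\nabla h=0$, so $\Omega$ is not contained in the half-space $\{x\cdot p>0\}$. Thus $\Sigma$ has diameter greater than $\Lambda$, and the monotonicity formula gives $\area(\Sigma)\ge\Lambda/C(n,c)$. In contrast with the mountain pass level, the area of such solutions cannot be bounded in terms of $n$ and $c$ alone.

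\end{document}
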